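\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}

\begin{document}

\title{Channel polarization with large kernels: The optimal rate, and capacity-achieving codes that run in linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Codes are constructed that approach the capacity of any discrete memoryless channel with linear complexity and nearly optimal reliability. For every block-length $N$ and every sufficiently small gap $\delta$ to capacity, there is a code with probability of block error at most $2\exp(-N\delta^{2+O(1/\log\log(1/\delta))})$ whose encoder and decoder take $O(N)$ steps on a random-access machine. The implied constants do not depend on $\delta$. Comparable rate and reliability were previously known with complexity $O(N\log N)$. The construction rests on a sharp polarization theorem. For every binary-input channel that is neither perfect nor useless, the fastest polarization attainable with kernels of size at most $\ell$ has exponent $\frac12-(\log\lambda+o(1))/\log\ell$, where $\lambda\approx1.61$ is an explicit Gaussian integral. The converse half of this theorem holds for all choices of kernels.
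\end{abstract}

\section{Introduction and overview}

Polar codes \cite{Arikan} achieve the symmetric capacity of every binary-input discrete memoryless channel (B-DMC), with complexity $O(N\log N)$ and probability of block error $O(N^{-1/4})$ at block-length $N$. One line of later work brought their rate and reliability close to those of random codes. Another lowered their complexity to $O(N\log\log N)$, at a heavy cost in reliability. This paper keeps the rate and reliability of the first line while lowering the complexity to $O(N)$. It also determines how fast a channel can be polarized by kernels of a given large size.

In this section we fix the notation, state the two theorems, and compare them with what was known.

\subsection{Preliminaries}

Logarithms are to base 2, $h$ is the binary entropy function, and $\Phi$ is the standard normal distribution function. We write $x_1^n$ for $(x_1,\ldots,x_n)$. The letter $C$ denotes a positive absolute constant whose value may change between appearances. Both theorems involve the number
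\[
\lambda=\int_{-\infty}^{\infty}\sqrt{\Phi(x)\Phi(-x)}\,dx\approx 1.61 .
\]
Note that $\lambda\ge 2\int\Phi(x)\Phi(-x)\,dx=2/\sqrt\pi>1.1$.

A \emph{source} is a pair $S=(X,Y)$, where $X$ is a random bit and $Y$ takes finitely many values. Put $p=\Pr(X=1\mid Y)$ and $\iota=-\log P(X|Y)$. The parameters of $S$ are
\[
H=\E\,\iota=\E\,h(p),\qquad V=\Var\iota,\qquad Z=\E\,2\sqrt{p(1-p)},\qquad D=\min\{Z,\,1-Z^2\}.
\]
A B-DMC $W$ with uniform input is a source for which $1-H$ is the symmetric capacity $I(W)$ and $Z$ is the Bhattacharyya parameter. The parameter $D$ measures how far a source is from being polarized, as the following bounds show. They are proved in the Appendix.

\begin{Proposition}\label{basic}
Every source satisfies $Z^2\le H\le Z$, $V\le CD$, and
\[
\min\{H,1-H\}\le D\le 2\sqrt{\min\{H,1-H\}} .
\]
\end{Proposition}

As in \cite{Arikan}, complexity means running time on a single processor with random-access memory. Words have $O(\log N)$ bits, and a memory access or an arithmetic operation on words is one step. Inputs and outputs are stored one symbol per word. The description of the code is held in $O(N)$ words of read-only memory, and the time needed to find that description is not counted.

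\subsection{Rate of polarization}

\subsubsection{Kernels and trees}
A \emph{kernel} of size $k\ge2$ is an invertible $k\times k$ matrix $G$ over GF(2). Take $k$ independent copies $(X_j,Y_j)$ of $S$ and put $U_1^k=X_1^kG$. The \emph{children} of $S$ under $G$ are the sources
\[
S_t=\bigl(U_t,\,(Y_1^k,U_1^{t-1})\bigr),\qquad 1\le t\le k .
\]
By the chain rule, $\sum_tH(S_t)=kH(S)$. The kernel of \cite{Arikan} is $F=\left[\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right]$.

A \emph{polarization tree} for $S$ is a finite tree of sources, rooted at $S$, in which each internal node is split into its children by a kernel of its own. The \emph{length} $b$ of a node is the product of the kernel sizes used above it, so the root has $b=1$. We have
\begin{equation}\label{conserve}
\sum_{\text{leaves}}\frac1b=1,\qquad \sum_{\text{leaves}}\frac Hb=H(S).
\end{equation}
The \emph{unpolarized mass} of the tree is $\Gamma=\sum_{\text{leaves}}H(1-H)/b$. Let $\Gamma_\ell(S,N)$ be its least value over all trees with kernel sizes at most $\ell$ and lengths at most $N$.

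\subsubsection{The optimal rate}

\begin{Theorem}\label{thm:rate}
For every $\epsilon\in(0,0.1)$ there are constants $A$ and $\ell_\epsilon$ such that, for every source $S$ and all $N\ge\ell\ge\ell_\epsilon$,
\[
A^{-1}H(S)\bigl(1-H(S)\bigr)\,N^{-\frac12+\frac{\log(\lambda-\epsilon)}{\log\ell}}
\;\le\;\Gamma_\ell(S,N)\;\le\;
A\,(N/\ell)^{-\frac12+\frac{\log(\lambda+\epsilon)}{\log\ell}} .
\]
\end{Theorem}

The proof is in Sect.~\ref{sec:rate}.

The lower bound restricts the rate of polar codes. In a code of block-length $N$ built on a tree for $W$, each leaf supplies $N/b$ coordinate channels. Let $H_i$ and $Z_i$ be their parameters. Suppose that the information set $\mathcal A$ satisfies $\sum_{i\in\mathcal A}Z_i\le1$, so that the union bound of \cite{Arikan} on the error probability is not vacuous. Then the rate $R$ satisfies
\begin{equation}\label{gap}
I(W)-R=\frac1N\sum_{i\notin\mathcal A}(1-H_i)-\frac1N\sum_{i\in\mathcal A}H_i\;\ge\;\Gamma-\frac2N .
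\end{equation}

\subsection{Coding theorem}

Let $W$ now be any discrete memoryless channel (DMC) with finite input and output alphabets. Let $Q$ be an input distribution with mutual information $I=I(Q,W)>0$. A uniform $Q$ gives the symmetric capacity, and an optimal $Q$ gives the Shannon capacity. We write $P_e$ for the probability of block error when the message is uniform.

\begin{Theorem}\label{thm:code}
Fix $W$, $Q$, and a constant $c>4\log\lambda\approx2.77$. There are constants $\delta_0>0$ and $A$ such that, for every $\delta\in(0,\delta_0]$ and every $N\ge1$, some code of block-length $N$ and rate at least $I-\delta$ has
\[
P_e\le 2\exp\left(-N\delta^{\,2+c/\log\log(1/\delta)}\right)
\]
and can be encoded and decoded in at most $AN$ steps.
\end{Theorem}

The proof occupies Sects.~\ref{sec:tree}--\ref{sec:code}. Three special cases may be noted, all with complexity $O(N)$.
\begin{itemize}
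\item At a fixed rate below $I$, we have $P_e=e^{-\Omega(N)}$.
\item At gap $N^{-\rho}$ with $0<\rho<\frac12$, we have $P_e\le\exp(-N^{1-2\rho-o(1)})$.
\item At gap $N^{-1/2+a/\log\log N}$ with $a>\log\lambda$, we have $P_e\to0$.
\end{itemize}

The complexity is of optimal order. On a channel of positive dispersion, the best codes have $-\ln P_e=\Theta(N\delta^2)$ when the gap $\delta$ to capacity tends to zero and $N\delta^2\to\infty$ \cite{AW,PV}. So the 2 in the exponent cannot be lowered either. We do not know whether the term $c/\log\log(1/\delta)$ can be removed, and we return to this in Sect.~\ref{sec:remarks}.

\subsection{Relations to previous work}

At a fixed rate, the error bound of \cite{Arikan} was improved to $2^{-N^\beta}$, for all $\beta<\frac12$ in \cite{AT} and, with large kernels, for all $\beta<1$ in \cite{KSU}. A polynomially small gap to capacity was established in \cite{GX,HAU} and sharpened in \cite{MHU}. With large kernels, the gap $N^{-1/2+\epsilon}$ was reached for erasure channels in \cite{PU,FHMV} and for binary-input symmetric channels in \cite{GRY}.

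The two results closest to Theorem~\ref{thm:code} are due to Wang and Duursma \cite{WD} and to Wang \cite{Wang}; the second builds on the pruned polar codes of \cite{WDprune}. All three results below hold for every DMC, with any fixed $\pi,\rho,\tau>0$ such that $\pi+2\rho<1$.
\begin{center}
\begin{tabular}{llll}
 & gap & $P_e$ & complexity\\ \hline
\cite{WD} & $N^{-\rho}$ & $\exp(-N^{\pi})$ & $O(N\log N)$\\
\cite{Wang} & $N^{-\rho}$ & $\exp(-(\log N)^{\tau})$ & $O(N\log\log N)$\\
Theorem~\ref{thm:code} & $N^{-\rho}$ & $\exp(-N^{1-2\rho-o(1)})$ & $O(N)$
\end{tabular}
\end{center}
Concatenated expander codes \cite{BZ,GI} have linear complexity and exponentially small error at a fixed rate, but their cost per bit grows as the gap shrinks. A bounded cost per bit was known for the erasure channel \cite{PSU}.

As for Theorem~\ref{thm:rate}, the analyses in \cite{FHMV,GRY} lose a power of $\log\ell$ at each level of the tree, and give the exponent $\frac12-O(\log\log\ell/\log\ell)$. The constant $\lambda$ was found by Pfister and Urbanke \cite{PU}, in a heuristic calculation for Reed--Solomon kernels on large-alphabet erasure channels. Theorem~\ref{thm:rate} shows that it governs all binary-input channels. For the kernel $F$, a converse is given in \cite{HAU}. We know of no earlier converse that separates all kernels of a given size from the exponent $\frac12$.

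Several of our tools are borrowed. We use the source-coding form of polarization \cite{ArikanSource}, Lyapunov functions \cite{HAU,MHU}, node-dependent kernels \cite{YB,GRY,WD}, and pruning \cite{WDprune}. Each reliable synthetic channel receives its own outer code, as in \cite{MELK,GB}, and our outer codes are expander codes \cite{SS,Spielman}. Tabulating a computation on short blocks is the device of \cite{FourRussians}. Source codes are turned into channel codes by chaining \cite{BM,MHUasym} and constant-composition matching \cite{SB}.

The linear complexity comes from combining three kinds of kernel. A single tabulated kernel of size $\Theta(\log(1/\delta))$ is used first. It leaves a typical bit so nearly polarized that a bounded number of further steps with $F$ suffices on average. The bits that remain unpolarized after many such steps are so few that large kernels can be applied to them by exhaustive enumeration.

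\subsection{Paper outline}

Section~\ref{sec:step} studies a single step of polarization, and Sect.~\ref{sec:rate} proves Theorem~\ref{thm:rate}. Section~\ref{sec:tree} builds the tree on which the codes are based. Section~\ref{sec:source} uses it to compress a source with side information, and Sect.~\ref{sec:code} derives Theorem~\ref{thm:code}. Section~\ref{sec:remarks} discusses what remains open. The elementary auxiliary results are proved in the Appendix.

\section{Single-step transformations}\label{sec:step}

\subsection{The kernel $F$}

Let $\psi(x)=(\log(2/x))^{-1/4}$ for $0<x\le1$, and $\psi(0)=0$. This function is increasing and satisfies $x\le\psi(x)\le1$. The next result is proved in the Appendix.

\begin{Proposition}\label{F}
Let $S^-$ and $S^+$ be the children of $S$ under $F$. One of $D(S^-)$, $D(S^+)$ is at most $D(S)^2$, and the other is at most $2D(S)$. Moreover, there are an absolute constant $\theta\in(0,1)$ and a function $\Psi$ of sources such that
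\[
\psi(D)\le\Psi\le C\psi(D),\qquad \Psi(S^-)+\Psi(S^+)\le2\theta\,\Psi(S).
\]
\end{Proposition}

\subsection{Random kernels}

\begin{Proposition}\label{random}
Let $G$ be a uniformly random kernel of size $\ell$, and put $x_t=(t-\ell H(S))/\sqrt\ell$. Then
\begin{equation}\label{tail}
\E_G\,D(S_t)\le C\,2^{-x_t^2/C},\qquad 1\le t\le\ell .
\end{equation}
Furthermore, as $\ell\to\infty$, uniformly in $S$,
\begin{align}
\ell^{-1/2}\sum_t\E_G\sqrt{V(S_t)}&\le\lambda\sqrt{V(S)}+o(1),\label{sharpV}\\
\ell^{-1/2}\sum_t\E_G\,D(S_t)^{1/3}&\le C\sqrt{V(S)}+o(1).\label{sharpD}
\end{align}
\end{Proposition}

\begin{IEEEproof}
Write $H=H(S)$, $\bar h_t=\E_GH(S_t)$, and $\Lambda=-\log P(X_1^\ell|Y_1^\ell)$. Thus $\Lambda$ is a sum of $\ell$ independent copies of $\iota$. The columns of $G$ are exchangeable and conditioning reduces entropy, so $\bar h_t$ is nonincreasing in $t$.

Two distinct vectors agree in their first $t$ coordinates after multiplication by $G$ with probability at most $2^{-t}$. Hence, for each fixed value of $(X_1^\ell,Y_1^\ell)$,
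\begin{equation}\label{hash}
\E_G\,\frac1{P(X_1^\ell\mid Y_1^\ell,U_1^t)}\le1+2^{\Lambda-t}.
\end{equation}
Jensen's inequality gives the first of the following bounds. Adding $t-\ell H=\E(t-\Lambda)$ to both of its sides gives the second:
\begin{equation}\label{sums}
\sum_{s>t}\bar h_s\le\E\log(1+2^{\Lambda-t}),\qquad
\sum_{s\le t}(1-\bar h_s)\le\E\log(1+2^{t-\Lambda}).
\end{equation}

\emph{Proof of \eqref{tail}.}
We have $\iota\ge0$ and $\E\,2^{3\iota/4}=\E[p^{1/4}+(1-p)^{1/4}]\le2$. By Taylor's formula there is therefore an absolute constant $A_0\ge1$ with $\E\,2^{\rho(\iota-H)}\le2^{A_0\rho^2}$ for $|\rho|\le\frac12$.

Suppose that $j=t-\ell H\ge4\sqrt\ell$. Put $t'=\lceil\ell H+j/2\rceil$, so that $t-t'\ge j/4$, and put $\rho=j/(4A_0\ell)\le\frac14$. Use monotonicity, \eqref{sums} at $t'$, and the inequality $\log(1+y)\le2y^\rho/\rho$. This gives
\[
\bar h_t\le\frac4j\sum_{s>t'}\bar h_s\le\frac8{j\rho}\,2^{A_0\rho^2\ell-\rho j/2}\le2A_0\,2^{-x_t^2/(16A_0)} .
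\]
If $j=\ell H-t\ge4\sqrt\ell$, the second inequality in \eqref{sums}, at $t'=\lfloor\ell H-j/2\rfloor$, gives the same bound for $1-\bar h_t$. For $|x_t|<4$ we only enlarge the constant. So, for all $t$,
\begin{equation}\label{dom}
\bigl|\bar h_t-1\{x_t\le0\}\bigr|\le C\,2^{-x_t^2/C}.
\end{equation}
Proposition~\ref{basic} and Jensen's inequality give
\begin{equation}\label{Dh}
\E_G\,D(S_t)\le2\sqrt{\min\{\bar h_t,1-\bar h_t\}},
\end{equation}
and \eqref{tail} follows.

\emph{Proof of \eqref{sharpV} and \eqref{sharpD}.}
Since $V\le C$, it suffices to take a sequence of sizes $\ell\to\infty$ and of sources with $V(S)\to\sigma^2$, and to prove the bounds along a subsequence. The third moment of $\iota$ is uniformly bounded. So $(\Lambda-\ell H)/\sqrt\ell$ tends in law to a centered normal variable of variance $\sigma^2$, which is a point mass if $\sigma=0$. Let $q(x)$ be the probability that this limit exceeds $x$.

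For $x\ne0$, put $t=\lceil\ell H+x\sqrt\ell\rceil$ and $\bar h(x)=\bar h_t$. Here we set $\bar h_t=1$ for $t\le0$ and $\bar h_t=0$ for $t>\ell$; such indices contribute nothing to the sums being estimated. For $1\le t\le\ell$, let $p_t$ be the posterior probability that $U_t=1$ given $(Y_1^\ell,U_1^{t-1},G)$, so that $\bar h_t=\E\,h(p_t)$.

The event $\Lambda\le t-\ell^{1/4}$ has probability tending to $1-q(x)$. On this event, \eqref{hash} at $t-1$ shows that the posterior probability of the true $X_1^\ell$ tends to 1 in probability. Consequently
\begin{equation}\label{known}
h(p_t)=o(1)\ \text{ on an event of probability at least }1-q(x)-o(1).
\end{equation}
It follows that $\limsup\bar h(x)\le q(x)$. (For $t\le0$ this holds because $\Lambda\ge0$.)

The functions $\bar h(x)-1\{x<0\}$ and $q(x)-1\{x<0\}$ both have integral zero, the first because $\sum_t\bar h_t=\ell H$. By \eqref{dom} and dominated convergence, $(\bar h-q)_+\to0$ in $L^1$. Therefore $\bar h-q\to0$ in $L^1$, and we may assume that $\bar h(x)\to q(x)$ for almost every $x$.

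Fix such an $x$. The variable $h(p_t)$ lies in $[0,1]$, satisfies \eqref{known}, and has mean tending to $q(x)$. It must therefore tend in law to a Bernoulli variable of mean $q(x)$. For any source,
\[
V=\Var h(p)+\E\Bigl[p(1-p)\log^2\frac p{1-p}\Bigr].
\]
The expression in brackets is continuous in $p$ and vanishes wherever $h(p)\in\{0,1\}$. Hence $\limsup\E_GV(S_t)\le q(x)(1-q(x))$.

Now write the left sides of \eqref{sharpV} and \eqref{sharpD} as integrals over $x$. By \eqref{tail} and $V\le CD$, the integrands are dominated by $C2^{-x^2/C}$. Using Jensen's inequality, \eqref{Dh}, and Fatou's lemma, we bound the two upper limits by
\[
\int\sqrt{q(1-q)}\,dx=\lambda\sigma
\qquad\text{and}\qquad
2^{1/3}\int\min\{q,1-q\}^{1/6}\,dx=C\sigma . 
\]
\end{IEEEproof}

\subsection{Arbitrary kernels}

No kernel polarizes a source more than a maximum-distance-separable kernel would polarize an erasure channel of the same entropy. The precise statement is as follows.

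\begin{Proposition}\label{major}
Let $G$ be any kernel of size $k$, and let $B$ be binomial with parameters $k$ and $1-H(S)$. For every concave function $f$ on $[0,1]$,
\[
\sum_{t=1}^kf\bigl(1-H(S_t)\bigr)\ge\sum_{j=1}^kf\bigl(\Pr(B\ge j)\bigr).
\]
\end{Proposition}

\begin{IEEEproof}
Fix a set $\mathcal I\subset\{1,\ldots,k\}$ of size $r$. Let $\Xi$ be uniform on the subspace $\{\xi:(\xi G)_t=0\text{ for }t\notin\mathcal I\}$ and independent of $(X_1^k,Y_1^k)$. Send $\Xi$ through the memoryless channel $\xi_j\mapsto(\xi_j\oplus X_j,Y_j)$. The mutual information between input and output is
\[
H(\Xi\oplus X_1^k\mid Y_1^k)-H(X_1^k\mid Y_1^k)=r-H(U_{\mathcal I}\mid U_{\mathcal I^c},Y_1^k)\ge\sum_{t\in\mathcal I}\bigl(1-H(S_t)\bigr).
\]

We compare this channel with an erasure channel, by the argument used for more capable channels \cite{ElGamal}. Write $u*p=u(1-p)+(1-u)p$. Mrs.~Gerber's lemma \cite{WZ} states that $y\mapsto h(h^{-1}(y)*p)$ is convex on $[0,1]$. So one use of the channel with a Bernoulli$(u)$ input carries information
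\[
\E[h(u*p)-h(p)]\le\E[1-h(p)]\,h(u)=(1-H(S))\,h(u).
\]
The right side is the information carried by an erasure channel of capacity $1-H(S)$. Apply this inequality to one coordinate, conditionally on the outputs of all the others. It shows that replacing that coordinate by the erasure channel does not decrease the total mutual information.

After all $k$ coordinates have been replaced, the mutual information is at most $\E\min\{r,B\}$. Thus
\[
\sum_{t\in\mathcal I}\bigl(1-H(S_t)\bigr)\le\E\min\{r,B\}=\sum_{j=1}^r\Pr(B\ge j),
\]
with equality when $r=k$. In other words, the sequence $1-H(S_t)$ is majorized by the sequence $\Pr(B\ge j)$. Karamata's inequality completes the proof.
\end{IEEEproof}

\section{Rate of polarization}\label{sec:rate}

We prove Theorem~\ref{thm:rate} by following one Lyapunov function down the tree for each of the two bounds.

\subsection{The upper bound}

\begin{Proposition}\label{step}
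For every $\epsilon\in(0,0.1)$ there is an $\eta\in(0,1]$ such that the following holds for all large $\ell$. Put
\[
\varphi=\sqrt V+\eta D^{1/3},\qquad \alpha=\frac{\log(\lambda+\epsilon)}{\log\ell}.
\]
Then every source $S$ has a kernel of size $k\in\{2,\ell\}$ with $\sum_t\varphi(S_t)\le k^{1/2+\alpha}\varphi(S)$.
\end{Proposition}

\begin{IEEEproof}
Choose $\eta$ so that $C\eta\le\epsilon$ for the constant $C$ in \eqref{sharpD}. Write $D=D(S)$. By Props.~\ref{basic} and~\ref{F}, the kernel $F$ gives
\[
\varphi(S^-)+\varphi(S^+)\le\eta D^{1/3}(2^{1/3}+D^{1/3})+C\sqrt D .
\]
This is at most $\sqrt2\,\eta D^{1/3}\le\sqrt2\,\varphi(S)$ when $D\le D_1$, for some $D_1>0$ that depends only on $\eta$.

If $D>D_1$, use a random kernel of size $\ell$. By Prop.~\ref{random}, the mean of $\sum_t\varphi(S_t)$ is at most $\sqrt\ell\,[(\lambda+\epsilon)\sqrt{V(S)}+o(1)]$. For large $\ell$, the term $o(1)$ is less than $\eta D_1^{1/3}$. The mean is then at most $(\lambda+\epsilon)\sqrt\ell\,\varphi(S)=\ell^{1/2+\alpha}\varphi(S)$, and some kernel does as well as the mean.
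\end{IEEEproof}

Give each node the \emph{weight} $\varphi\,b^{-1/2-\alpha}$. A split by Prop.~\ref{step} does not increase the total weight, and the root has weight at most $C$. Split every node whose length is less than $N/\ell$. The leaves then have lengths between $N/\ell$ and $N$. We have $H(1-H)\le D\le\varphi/\eta$, and $\alpha\le\frac12$ for large $\ell$. Therefore
\[
\Gamma\le\frac1\eta\sum_{\text{leaves}}\varphi\,b^{-1/2-\alpha}\cdot b^{-1/2+\alpha}\le\frac C\eta\,(N/\ell)^{-1/2+\alpha}.
\]

\subsection{The lower bound}

For $\tau>0$, let $g(v)=v/\sqrt{v+\tau}$, which is increasing and concave on $[0,\infty)$. For $k\ge2$ and $0<z<1$, let $B$ be binomial with parameters $k$ and $z$. Put
\[
v_j=\Pr(B\ge j)\Pr(B<j),\qquad R(k,z)=\frac{\sum_{j=1}^kg(v_j)}{\sqrt k\;g(z(1-z))}.
\]
The following estimate is proved in the Appendix.

\begin{Lemma}\label{binomial}
For every $\epsilon>0$ there are $\tau\in(0,\frac12)$, $\beta>0$ and $k_0$ such that, for all $z$, we have $R(k,z)\ge1+\beta$ for $k\ge2$ and $R(k,z)\ge\lambda-\epsilon$ for $k\ge k_0$.
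\end{Lemma}

Put $\alpha'=\log(\lambda-\epsilon)/\log\ell$, and take $\ell$ so large that $k_0^{\alpha'}\le1+\beta$ and $\alpha'\le\frac12$. Then $R(k,z)\ge k^{\alpha'}$ whenever $2\le k\le\ell$. The function $f(z)=g(z(1-z))$ is concave and satisfies $f(z)=f(1-z)$. So Prop.~\ref{major} shows that every kernel of size $k\le\ell$ satisfies
\[
\sum_tf(H(S_t))\ge k^{1/2+\alpha'}f(H(S)).
\]
Hence no split decreases the sum of $f(H)\,b^{-1/2-\alpha'}$ over the leaves. Also, $v\le g(v)\le v/\sqrt\tau$ for $0\le v\le\frac14$. Every admissible tree therefore satisfies
\[
H(S)(1-H(S))\le\sum_{\text{leaves}}f(H)\,b^{-1/2-\alpha'}\le\tau^{-1/2}N^{1/2-\alpha'}\,\Gamma .
\]
This proves Theorem~\ref{thm:rate}.

\section{A tree with bounded work per bit}\label{sec:tree}

From here on, $\gamma>0$ is a small parameter and $L=\log(1/\gamma)$. Asymptotic notation refers to $\gamma\to0$. Its constants may depend on the fixed source or channel and on the constant $a$ below, but not on $\gamma$ or $N$.

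\begin{Proposition}\label{tree}
Fix a source $S$ whose side information lies in $\mathcal Y$, and fix $a>\log\lambda$. For all small $\gamma$ there is a polarization tree for $S$ with the following properties.
\begin{enumerate}
\item Every leaf has $D\le\gamma b$. Every kernel has size at most $L$, and every internal node has $b<1/\gamma$.
\item The kernel at the root has size $\ell_0=\lfloor L/(2\log(2|\mathcal Y|))\rfloor$.
\item The sum of $4^k/b$ over all other internal nodes is $O(1)$, where $k$ is the kernel size at the node.
\item The number of nodes is at most $\gamma^{-1/2-a/\log L}$.
\end{enumerate}
\end{Proposition}

\begin{IEEEproof}
\emph{The root.}
Take a random kernel of size $\ell_0$. Let $e_t$ be the smaller of 1 and the right side of \eqref{tail}. By Markov's inequality,
\[
\E_G\,\psi(D(S_t))\le\psi(\sqrt{e_t})+\sqrt{e_t}\le C(1+|x_t|)^{-1/2}.
\]
The sum over $t$ is at most $C\ell_0^{3/4}$. So we can fix a kernel at the root with
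\begin{equation}\label{root}
\frac1{\ell_0}\sum_t\Psi(S_t)\le C\ell_0^{-1/4}=O(L^{-1/4}).
\end{equation}

\emph{The other nodes.}
With $\theta$ as in Prop.~\ref{F}, put
\[
d=\lceil L/\log^2L\rceil,\qquad \ell=\lfloor\tfrac d4\log(1/\theta)\rfloor ,
\]
so that $\log\ell=(1+o(1))\log L$. Choose $\epsilon\in(0,0.1)$ with $\log(\lambda+\epsilon)<a$. A node other than the root is made a leaf if and only if $D\le\gamma b$. Internal nodes at depths $1,\ldots,d$ are split by $F$. Deeper internal nodes are split as in Prop.~\ref{step}, with these values of $\epsilon$ and $\ell$.

Since $D\le1$, every internal node has $b<1/\gamma$, and hence has depth less than $L$. Properties 1 and 2 follow.

\emph{The work.}
Let $m_i$ be the sum of $1/b$ over the internal nodes at depth $i$. It is nonincreasing in $i$. For $1\le i\le d+1$, Prop.~\ref{F} and \eqref{root} bound the sum of $\Psi/b$ over the nodes at depth $i$ by $O(\theta^iL^{-1/4})$. An internal node at such a depth has $D>\gamma$, so it has $\Psi\ge(L+1)^{-1/4}$. The powers of $L$ cancel, and we obtain
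\begin{equation}\label{survive}
m_i=O(\theta^i),\qquad 1\le i\le d+1 .
\end{equation}
Because $4^\ell\le\theta^{-d/2}$, the sum in property 3 is at most
\[
16\sum_{i=1}^dm_i+L\,4^\ell m_{d+1}=O(1)+O(L\theta^{d/2})=O(1).
\]

\emph{The number of nodes.}
Each depth up to $d+1$ has at most $b_1=\ell_02^d$ nodes. Use the weights of Sect.~\ref{sec:rate}. The total weight at depth $d+1$ is at most $Cb_1$, and by Prop.~\ref{step} the same bound holds at every greater depth. An internal node at one of these depths has $D>\gamma b$ and $b<1/\gamma$. So its weight is at least
\[
\eta(\gamma b)^{1/3}b^{-1/2-\alpha}\ge\eta\gamma^{1/2+\alpha}.
\]
Each depth therefore has $O(b_1\gamma^{-1/2-\alpha})$ internal nodes, and the tree has $O(L^2b_1\gamma^{-1/2-\alpha})$ nodes in all. Finally, $L^2b_1=\gamma^{-o(1/\log L)}$ and $\alpha=(\log(\lambda+\epsilon)+o(1))/\log L$. This gives property 4.
\end{IEEEproof}

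\section{Compression with side information}\label{sec:source}

The pruning rule $D\le\gamma b$ is chosen so that every leaf, whatever its length, costs about $\gamma N$ bits beyond its entropy. The nearly deterministic leaves are handled by the following syndrome code, which is constructed in the Appendix.

\begin{Lemma}\label{syndrome}
For all integers $m,s\ge1$ there is a GF(2)-linear map from $m$ bits to at most $Cs\log^9(2+m/s)$ bits that can be evaluated in $Cm$ steps. Any vector of weight at most $s$ can be recovered from its image in $Cm$ steps.
\end{Lemma}

\begin{Proposition}\label{sketch}
Fix a pair $(X,Y)$ over arbitrary finite alphabets, and fix $a>\log\lambda$. Let $\gamma$ be small enough, let $N\ge1/\gamma$, and put
\begin{equation}\label{Delta}
\Delta=N\gamma^{1/2-a/\log L}.
\end{equation}
For every $n\le N$ there is a map from $X_1^n$ to a string of at most $nH(X|Y)+\Delta$ bits, called the \emph{sketch}, with the following properties. For i.i.d.\ pairs $(X_j,Y_j)$, a decoder recovers $X_1^n$ from the sketch and $Y_1^n$, except with probability at most $\gamma^{-1}e^{-2\gamma N}$. The map and the decoder each take $O(n+\Delta)$ steps.
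\end{Proposition}

\begin{IEEEproof}
Write $X$ as a fixed number of bits. Treat these bits one after another, adding each to the side information for the next. By the chain rule, this reduces the problem to a binary $X$, at the cost of constant factors in the overhead and the error probability. The estimates below leave room for these factors. Take the tree of Prop.~\ref{tree} with a constant $a'$ such that $\log\lambda<a'<a$.

\emph{Encoding.}
The root receives the $n$ bits. An internal node with kernel $G$ of size $k$ cuts the bits it receives into blocks of length $k$. It copies the fewer than $k$ leftover bits into the sketch. It multiplies each block by $G$, and passes the $t$th coordinates of the results to its $t$th child. In this way a node of length $b$ receives the bits of $m\le n/b$ independent copies of its source.

Call a leaf \emph{reliable} if $D=Z$. A reliable leaf writes into the sketch the image of its bits under Lemma~\ref{syndrome}, with $s=\lceil4\gamma N\rceil$. Every other leaf writes its bits unchanged.

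\emph{Length.}
Since $m/s\le1/\gamma$, a reliable leaf writes $O(\gamma NL^9)$ bits. Any other leaf has $1-H\le1-Z^2=D\le\gamma b$. So it writes $m\le nH/b+\gamma N$ bits. An internal node writes fewer than $L$ bits. By \eqref{conserve} and property 4, the sketch has length at most
\[
nH(X|Y)+O\bigl(\gamma NL^9\cdot\gamma^{-1/2-a'/\log L}\bigr)=nH(X|Y)+o(\Delta).
\]

\emph{Decoding.}
The decoder uses successive cancellation. For each copy of a node's source, it holds the two joint probabilities of the side information with the bit values 0 and 1. An internal node treats its children in order. For the $t$th child, it computes these pairs from its own pairs and from the bits returned by the earlier children. Each entry is a sum of at most $2^k$ products of $k$ entries. When all children have returned, the node multiplies each block by $G^{-1}$ and restores the leftover bits.

A reliable leaf first guesses each bit from the larger entry of its pair. It then adds the image of the guessed vector to the image stored in the sketch, and corrects the guesses by Lemma~\ref{syndrome}. Any other leaf reads its bits from the sketch. A decoder that meets an inconsistency, or exceeds its time bound, stops with an arbitrary output.

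\emph{Precision.}
Only sums and products of nonnegative numbers occur. We compute them in floating point with $\lceil3L\rceil$ bits of mantissa. A split of size $k$ multiplies the error in the logarithm of an entry by at most $k$, and adds $O(2^k\gamma^3)$ to it. Lengths are at most $L/\gamma$, depths are at most $L+1$, and $k\le L$. So the final error is $O(L^2\gamma)$, and every computed entry is within a factor $\sqrt2$ of the true one. A nonzero entry is at least $2^{-O(b)}$, so exponents also fit in $O(L)$ bits. Since $L\le\log N$, each number occupies $O(1)$ words.

\emph{Error probability.}
Consider a reliable leaf, and suppose that it is supplied with the true values of all earlier bits. Each guess is then a function of the side information of one copy of its source. So the $m$ guesses are wrong independently.

Let $P_0,P_1$ be the true entries for a given value of the side information. The rejected entry is at most twice the chosen one, so it is at most $\sqrt{2P_0P_1}$. Summing over the side information shows that a guess is wrong with probability at most $Z\le\gamma b$. The expected number of wrong guesses is thus at most $\gamma N$. By Chernoff's bound, their number exceeds $s$ with probability at most
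\[
e^{(e-1)\gamma N-4\gamma N}\le e^{-2\gamma N}.
\]
If this happens at no leaf, then induction along the decoding order shows that all bits are recovered. The number of leaves is $o(1/\gamma)$, and the union bound gives the claim.

\emph{Time.}
At the root we store three tables. Two of them give multiplication by $G$ and by $G^{-1}$. The third gives the pair for the $t$th child as a function of $(y_1^{\ell_0},u_1^{t-1})$. By property 2, they have $O((2|\mathcal Y|)^{\ell_0})=O(\gamma^{-1/2})$ entries. For each block, forming the first address takes $O(\ell_0)$ steps. Each child then needs one update of the address and one look-up. So the root costs $O(n)$ steps.

At any other internal node, direct enumeration costs $O(k^22^k)=O(4^k)$ steps per bit received. By property 3, these nodes cost $O(n)$ steps together. The leaves cost $O(n)$ steps by \eqref{conserve} and Lemma~\ref{syndrome}. The remaining overhead is $O(L)$ steps per node, which is $O(\Delta)$ in total.
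\end{IEEEproof}

\section{Channel coding}\label{sec:code}

We send the message without protection, and send its sketch as a new and shorter message. This is repeated until the remaining message is short enough for a code of constant rate.

\subsection{Two auxiliary codes}

The first auxiliary code gives the channel input the right composition. It is constructed in the Appendix.

\begin{Lemma}\label{shape}
Fix a finite alphabet. Let $\mathcal T$ be the set of strings of length $n\ge2$ with a given composition, and let $K\le\log|\mathcal T|-2$. There is an injection that maps $K$ bits to a string in $\mathcal T$ together with a tag of $O(\log n)$ bits. It can be computed and inverted in $O(n)$ steps.
\end{Lemma}

The second comes from Spielman's theorem \cite{Spielman}: there are binary codes of constant rate that can be encoded in linear time, and decoded in linear time from any pattern of errors in a constant fraction $\zeta>0$ of the positions. Since $I>0$, two inputs of $W$ have different output distributions. Repeating each code bit a constant number of times therefore makes the bit error probability $p$ as small as we wish. More than $\zeta n$ errors occur among $n$ bits with probability at most $2^np^{\zeta n}$, which is at most $e^{-n}$ for small $p$. So $K$ bits can be sent over $W$ with $O(K)$ channel uses, $O(K)$ steps, and error probability at most $e^{-K}$. We call this the \emph{terminal code}.

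\subsection{Proof of Theorem~\ref{thm:code}}

\emph{Parameters.}
Choose $a$ and $c'$ with $4\log\lambda<4a<c'<c$. Put $\gamma=\delta^{2+c'/\log\log(1/\delta)}$, and define $\Delta$ by \eqref{Delta}. As $\delta\to0$, we have $\log L=\log\log(1/\delta)+O(1)$, and so
\[
\Delta/N=\delta^{\,1+(c'/2-2a+o(1))/\log\log(1/\delta)} .
\]
It follows that
\begin{equation}\label{params}
L\Delta=o(N\delta),\qquad\text{and}\qquad \delta^{\,2+c/\log\log(1/\delta)}\le\frac{\gamma}{2L^2}\ \text{ for small }\delta .
\end{equation}
If $\gamma N<L^2$, the bound claimed in the theorem exceeds 1, and there is nothing to prove. So assume $\gamma N\ge L^2$. Then $N$ is large and $\Delta\ge\sqrt N$. It suffices to show that $P_e\le2e^{-\gamma N}$.

\emph{Lengths.}
Let $(X,Y)$ be the input and output of $W$ under $Q$, and put $\kappa=H(X|Y)/H(X)<1$. Define $K_0=\lceil N(I-\delta)\rceil$ and, for $j\ge0$,
\[
n_j=\Bigl\lceil\frac{K_j+\Delta}{H(X)}\Bigr\rceil,\qquad K_{j+1}=\lceil n_jH(X|Y)+2\Delta\rceil .
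\]
Then $K_{j+1}\le\kappa K_j+O(\Delta)$, and so $K_j\le\kappa^jK_0+O(\Delta)$. Since $\Delta\ge\gamma N$, some $J\ge1$ with $J=O(L)$ has $\Delta\le K_J=O(\Delta)$.

The code has stages $0,\ldots,J-1$, of lengths $n_j$, followed by the terminal code for $K_J$ bits. Because $(1-\kappa)H(X)=I$, its total length is at most
\[
\frac{K_0}{I}+O(L\Delta)\le N-\frac{N\delta}I+o(N\delta)\le N .
\]
In particular, every $n_j$ is at most $N$. Any unused positions are filled with a fixed symbol.

\emph{One stage.}
Let $\mathcal T_j$ be a set of strings of length $n_j$ over the support of $Q$, with one composition, in which each letter $x$ occurs within 1 of $n_jQ(x)$ times. By Stirling's formula,
\[
\log|\mathcal T_j|\ge n_jH(X)-O(\log N)\ge K_j+2,\qquad Q^{n_j}(\mathcal T_j)\ge N^{-O(1)} .
\]
Stage $j$ maps its $K_j$ message bits to a string in $\mathcal T_j$ and a tag, by Lemma~\ref{shape}. It applies a permutation $\pi_j$ to the positions of the string and transmits the result. The sketch of the transmitted string from Prop.~\ref{sketch}, together with the tag, fits in $K_{j+1}$ bits. These bits, padded if necessary, are the message of the next stage, or of the terminal code if $j=J-1$.

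The receiver decodes the terminal code and then works backward. At stage $j$ it knows the sketch and the tag. It recovers the transmitted string from the sketch and the channel output, undoes $\pi_j$, and inverts the map of Lemma~\ref{shape}.

\emph{Error probability.}
Choose the permutations independently and uniformly at random. The message of stage $j$ does not depend on $\pi_j$, so the string sent at that stage is uniform on $\mathcal T_j$. The input and output of the stage are therefore distributed as $n_j$ independent copies of $(X,Y)$, conditioned on the event $X_1^{n_j}\in\mathcal T_j$. This conditioning increases probabilities by a factor of at most $N^{O(1)}$.

If the overall decoding fails, then the terminal code fails or some stage fails when given its true sketch. On average over the permutations,
\[
P_e\le JN^{O(1)}\gamma^{-1}e^{-2\gamma N}+e^{-\Delta}.
\]
The logarithm of $JN^{O(1)}\gamma^{-1}$ is $O(L+\log(\gamma N))$. This is $o(\gamma N)$, because $\gamma N\ge L^2$. Hence the average is at most $2e^{-\gamma N}$, and we fix permutations that do as well as the average.

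\emph{Complexity.}
Stage $j$ takes $O(n_j+\Delta)$ steps to encode or decode, and the terminal code takes $O(\Delta)$. By \eqref{params}, the total is $O(N+L\Delta)=O(N)$. The kernels, tables, graphs and permutations occupy $O(N)$ words. This proves Theorem~\ref{thm:code}.

\section{Concluding remarks}\label{sec:remarks}

\subsection{The remaining factor}

The ideal statement would be $P_e\le2\exp(-\Omega(N\delta^2))$ for all $N$ and $\delta$, with linear or even polynomial complexity. We have neither proved nor disproved it.

Theorem~\ref{thm:rate} does show that polar codes with small kernels cannot give it. Enumeration over a kernel takes polynomial time only if the kernel has size $O(\log N)$. Take any B-DMC with $0<I(W)<1$, and any polar code with such kernels that satisfies the hypothesis of \eqref{gap}. Its gap is at least
\[
N^{-1/2+(\log\lambda-o(1))/\log\log N}.
\]
Theorem~\ref{thm:code} attains this gap, including the constant $\log\lambda$, in linear time. A smaller gap from polar codes of this kind would require larger kernels, together with a fast way to process them.

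\subsection{The machine model}

The bound $O(N)$ counts steps of a random-access machine and uses a table at the root. It is not a bound on the size of Boolean circuits, and we do not know whether circuits of linear size can achieve the same performance.

The table can be dropped at a small cost. If the root is split by $F$, then \eqref{survive} becomes $m_i\le\min\{1,O(L^{1/4}\theta^i)\}$, and the sum in property 3 becomes $O(\log L)$. The rest of the proof is unchanged. Theorem~\ref{thm:code} thus holds without tabulated kernels, with complexity $O(N\log\log(1/\delta))$. This version already combines the reliability of \cite{WD} with the complexity of \cite{Wang}.

\subsection{Code construction}

Like the main theorem of \cite{WD}, Theorem~\ref{thm:code} is an existence result. We have not analyzed the cost of finding the kernels, graphs and permutations. For binary-input symmetric channels, \cite{GRY} gives a polynomial-time construction with weaker parameters. Our constants are very large, and the codes are not proposed for practical use.

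\appendix

\subsection{Proof of Proposition~\ref{basic}}

The standard bounds $4p(1-p)\le h(p)\le2\sqrt{p(1-p)}$ and Jensen's inequality give $Z^2\le H\le Z$. Hence $\min\{H,1-H\}\le D$. They also give $Z\le\sqrt H$ and $1-Z^2\le2(1-Z)\le2(1-H)$, which yield the upper bound on $D$.

For the variance, we have
\begin{align*}
V&\le\E\,\iota^2=\E[p\log^2p+(1-p)\log^2(1-p)]\le C\,\E\sqrt{p(1-p)}\le CZ,\\
V&\le\E(\iota-1)^2=\E[p\log^2(2p)+(1-p)\log^2(2-2p)]\le C\,\E(1-2p)^2\le C(1-Z^2).
\end{align*}

\subsection{Proof of Proposition~\ref{F}}

Write $Z=Z(S)$ and $Z^\pm=Z(S^\pm)$. We use the known relations \cite{Arikan,ArikanSource,KU}
\begin{equation}\label{Zrel}
Z^+=Z^2,\qquad Z\sqrt{2-Z^2}\le Z^-\le2Z-Z^2 .
\end{equation}
The first follows by factoring the sum that defines $Z^+$. For the second, let $z_1,z_2$ be independent copies of $2\sqrt{p(1-p)}$. Then $Z^-=\E\sqrt{z_1^2+z_2^2-z_1^2z_2^2}$. The square root is convex in each variable and is at most $z_1+z_2-z_1z_2$.

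If $D=Z$, then $D(S^+)\le D^2$ and $D(S^-)\le2D$. If $D=1-Z^2$, then $D(S^-)\le1-(Z^-)^2\le D^2$ and $D(S^+)\le1-Z^4\le2D$. This proves the first claim.

Put $T=Z(1-Z)$, and let $T^\pm$ be its values at the children. Let $y_-$ and $y_+$ be the lower and upper bounds for $Z^-$ in \eqref{Zrel}. Using $y_++Z^-\le2$, we find
\[
T-\frac{T^-+T^+}2=\frac{y_+-Z^-}2+\frac{(Z^-)^2-y_-^2}2\ge\frac{y_+^2-y_-^2}4=\frac{T^2}2 .
\]
As $x\to0$, the ratio $(\psi(x^2)+\psi(2x))/(2\psi(x))$ tends to $(2^{-1/4}+1)/2<0.95$. Choose $D_0\in(0,\frac12)$ so that the ratio is at most $0.95$ for $x\le D_0$. Define $\Psi=\psi(D)+A_1T$, where $A_1=8/D_0^4$. Since $T\le D\le\psi(D)$, we have $\psi(D)\le\Psi\le(1+A_1)\psi(D)$.

If $D\le D_0$, the average of $\Psi$ over the two children is at most $\Psi-0.05\,\psi(D)$. If $D>D_0$, then $T\ge D_0^2/2$, and the average is at most
\[
1+A_1T-A_1T^2/2\le A_1T=\Psi-\psi(D).
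\]
So $\theta=1-0.05/(1+A_1)$ works in both cases.

\subsection{Proof of Lemma~\ref{binomial}}

By symmetry we may assume $z\le\frac12$. Put $\mu=\Var B=kz(1-z)$, so that $kz\le2\mu$. Then
\begin{equation}\label{R}
R=\frac{\sqrt{\mu+k\tau}}{\mu}\sum_jg(v_j)\ge\frac1{\sqrt\mu}\sum_jg(v_j).
\end{equation}
We will use the bounds
\begin{align*}
v_1&\ge\Pr(B=0)\Pr(B=1)\ge\mu(1-z)^{2k},\\
v_2&\ge\Pr(B=0)\Pr(B=2)\ge\tfrac14\mu^2(1-z)^{2k}.
\end{align*}

\emph{The first claim for $\mu\le2^{-11}$.}
Here $v_1\ge(1-4\mu)\mu$ and $v_2\ge\mu^2/8$. Since $g$ is increasing and concave with $g(0)=0$, the first two terms of \eqref{R} give
\[
R\ge\sqrt{\frac{\mu+2\tau}{\mu+\tau}}\left[1-4\mu+\frac\mu8\sqrt{\frac{\mu+\tau}{\mu^2+\tau}}\,\right].
\]
If $\mu\ge2^{11}\tau$, then $\mu^2+\tau\le2^{-10}\mu$. The bracket is then at least 1, and $R\ge\sqrt{1+\tau}$. If $\mu<2^{11}\tau$, then $R\ge\sqrt{1+2^{-12}}\,(1-2^{13}\tau)$. For each sufficiently small $\tau$, both bounds exceed 1.

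\emph{The first claim for $\mu\ge2^{-11}$.}
We show that $R$ is bounded below by a constant greater than 1 when $\tau$ is small. If not, there is a sequence of triples $(\tau,k,z)$ with $\tau\to0$ and $\limsup R\le1$. Pass to a subsequence on which $\mu$ has a limit, possibly infinite.

If $\mu\to\infty$, then the central limit theorem, Fatou's lemma and \eqref{R} give $\liminf R\ge\lambda>1$.

Otherwise, along a further subsequence, $B$ converges in law and in variance to a variable $B_\infty$. This variable is either Poisson with positive mean, or nondegenerate binomial with at least two trials. Fatou's lemma gives
\[
\liminf R\ge\frac{\sum_{j\ge1}\sqrt{\Var1\{B_\infty\ge j\}}}{\sqrt{\Var B_\infty}}>1 .
\]
The last step is the triangle inequality for $B_\infty=\sum_j1\{B_\infty\ge j\}$. It is strict because the first two indicators are not perfectly correlated. Both cases contradict the assumption.

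\emph{The second claim.}
Fix $\tau$ small enough for the first claim, and also so small that $\int g(\Phi(x)\Phi(-x))\,dx>\lambda-\epsilon$. Consider any sequence with $k\to\infty$. On a subsequence with $\mu\to\infty$, the central limit theorem and Fatou's lemma give $\liminf R>\lambda-\epsilon$. On a subsequence with $\mu$ bounded, we have
\[
R\ge\sqrt{k\tau}\;\frac{v_1}\mu\ge\sqrt{k\tau}\;4^{-4\mu}\to\infty .
\]
Hence $R\ge\lambda-\epsilon$ for all large $k$, uniformly in $z$.

\subsection{Proof of Lemma~\ref{syndrome}}

We iterate a reduction based on the expander codes of \cite{SS}. If $m<2^{36}s$, the identity map will do. Otherwise put $q=\lceil150\sqrt{ms}\rceil$. Form a bipartite graph with $m$ left vertices and ten groups of $q$ right vertices. Join each left vertex to one random vertex in each group, independently.

A set of $i\le2s$ left vertices has fewer than $8i$ neighbors only if at least $2i$ of its $10i$ edges land on vertices that are already hit. This has probability at most $2^{10i}(i/q)^{2i}$. Summing over all such sets gives at most
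\[
\sum_{i=1}^{2s}\Bigl(\frac{2^{10}e\,mi}{q^2}\Bigr)^i\le\sum_{i\ge1}4^{-i}<1 .
\]
So we can fix a graph in which every set of $i\le2s$ left vertices has at least $8i$ neighbors. Split the right vertices into pieces of degree at most $\lceil m/q\rceil$. This preserves the expansion and leaves $m'\le20q\le2^{12}\sqrt{ms}$ right vertices. Map a vector on the left to its $m'$ parities on the right. A vector of weight at most $s$ has an image of weight at most $10s$.

To invert this map, begin with the estimate zero. Call a parity violated if it differs between the estimate and the true vector. Repeatedly flip a bit of the estimate that lies in at least six violated parities. Each flip lowers the number of violations, which starts at no more than $10s$.

Suppose that the estimate is wrong in $i$ places, with $1\le i\le2s$. By expansion, at least $6i$ right vertices have exactly one neighbor among these places, and all of them are violated. So a flip is available. Also $6i\le10s$, so $i<2s$, and the next estimate is wrong in at most $2s$ places. The process therefore stops at the true vector, after at most $10s$ flips. If we keep a count of violations for each left vertex, the total time is $O(m+s\lceil m/q\rceil)=O(m)$.

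Now repeat the reduction with $(m',10s)$ in place of $(m,s)$. While $m/s\ge2^{36}$, we have $m'\le m/2$ and $m'/(10s)\le(m/s)^{3/4}$. So the running times sum to $O(m)$, and the number $r$ of reductions satisfies $(4/3)^r\le\log(2+m/s)$. The final length is at most $2^{36}10^rs\le2^{36}s\log^9(2+m/s)$. The reductions are inverted in reverse order.

\subsection{Proof of Lemma~\ref{shape}}

The method is a constant-composition matcher \cite{SB}, implemented in the manner of asymmetric numeral systems \cite{Duda}. Keep integers $0\le w<M$, starting from $(w,M)=(0,1)$. Let $\nu_x$ be the number of copies of the letter $x$ still to be output, and let $\nu=\sum_x\nu_x$. Perform the following two operations $n$ times.
\begin{enumerate}
\item While $M<n^2$, read the next message bit $u$ and replace $(w,M)$ by $(2w+u,2M)$. Use $u=0$ once the message is exhausted.
\item Write $w=\nu w'+\sum_{x'<x}\nu_{x'}+r$ with $0\le r<\nu_x$; this determines $w'$, $x$ and $r$. Output $x$, replace $(w,M)$ by $(\nu_xw'+r,\;\nu_x\lceil M/\nu\rceil)$, and decrease $\nu_x$ by one.
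\end{enumerate}
The tag is the final value of $w$.

The second operation preserves $w<M$. It multiplies $M$ by $\nu_x/\nu$, and by a further factor between 1 and $1+1/n$. So $M\le2en^2$ throughout, and the tag has $O(\log n)$ bits. The product of the ratios $\nu_x/\nu$ over all $n$ rounds is $1/|\mathcal T|$. Hence, if $K'$ bits are read in total, the final value of $M$ lies between $2^{K'}/|\mathcal T|$ and $e\,2^{K'}/|\mathcal T|$. Since $1\le M\le2en^2$, we get $K\le\log|\mathcal T|-2\le K'=O(n)$. The whole message is therefore read, in $O(n)$ steps.

The successive values of $M$ and of the $\nu_x$ depend only on the output string, so the receiver can recompute them. Given these values, each operation on $w$ can be undone. Starting from the tag and working backward recovers the message in $O(n)$ steps.

\end{document}
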